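\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\lk{\qopname\relax o{lk}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rema}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem*{conv}{Convention}

\title{Knots whose equilateral stick number exceeds the stick number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
It is shown that the stick number and the equilateral stick number are different knot invariants.
Moreover, almost all knots, and almost all prime knots, having stick number at most~$n$
have equilateral stick number at least~$(3/2-o(1))n$.
The reason is that polygons with~$n$ edges represent~$n^{(3+o(1))n}$ knot types, whereas
equilateral ones represent at most~$n^{(2+o(1))n}$. The lower bound is obtained by adding
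auxiliary rectangles to a configuration so that a topological code of the result
remembers the positions of the original parts.
The same method shows that the number of knots having arc index at most~$n$ is~$n^{(2+o(1))n}$.
It is also shown that the equilateral stick number never exceeds four times the stick number.
\end{abstract}
\maketitle

\section*{Introduction}
Every knot can be built from straight sticks, and it can also be built from sticks of equal length.
It is a long-standing question whether the second task ever requires more sticks than the first.
The question has mostly been studied by computer. E.\,Rawdon and R.\,Scharein~\cite{RS} searched for equilateral representatives of knots
with up to ten crossings and were left with a few candidates for a gap. The best known of them, $8_{19}$, was later
realized by an equilateral octagon by K.\,Millett~\cite{Mi}; see~\cite{ES} for further computations.
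The upper bounds in terms of the crossing number~$c$ are~$3(c+1)/2$ for arbitrary sticks (Huh--Oh~\cite{HO})
and~$2c+2$ for equal ones (Kim--No--Oh~\cite{KNO}). To our knowledge, the two numbers have not been shown to differ for any knot.

In the present paper we show that they differ for almost all knots, by a factor of at least~$3/2-o(1)$.
An arbitrary polygon has three degrees of freedom per edge, and an equilateral one has two.
It is routine to turn this into upper bounds~$n^{(3+o(1))n}$ and~$n^{(2+o(1))n}$ for the numbers of knot types.
The difficulty is to prove that the \emph{knot type} is sensitive to all three degrees of freedom, that is,
that the first bound is sharp.

The lower bounds that we know of are too weak for this. An exponential bound is given in~\cite{EHLN} for knots with a given petal number.
A superexponential one for knots with a given arc index is due to A.\,Malyutin and M.\,Stupakov~\cite{MS}.
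A.\,Kolpakov and I.\,Rivin~\cite{KR} show that the number of knots with stick number at most~$n$ is~$n^{\Theta(n)}$. Their upper bound
is the one just mentioned, and their lower bound has a much smaller exponent.
(We quote~\cite{MS} and~\cite{KR} from memory, and nothing below depends on them.)

Our construction resembles the device behind the main theorem of I.\,Dynnikov and V.\,Shastin~\cite{DS}.
They have a topological code of a rectangular diagram of a surface, which in general forgets where the rectangles are.
In~\cite[Lemma~5.1]{DS} they insert thin auxiliary strips between the levels of a given link diagram, after which
the code determines the order of all levels. We work with polygons. We use
additional rectangular components of a link, which we call rulers, and our code is the table of linking numbers.
No contact topology is involved. Two things have to be ensured. The rulers must be few, so
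we read the coordinates only approximately, and many components share the same rulers.
The link must also be converted into a knot, at a small cost and without losing the code.

Separating two classes of objects by counting degrees of freedom is a known method in combinatorial geometry,
see Goodman--Pollack~\cite{GP} and Alon--Scheinerman~\cite{AS}. The closest analogue of our count is that of disk graphs and unit disk graphs
by McDiarmid--M\"uller~\cite{MM}, where the exponents are also~$3$ and~$2$. There, and in~\cite{Sa}, lower bounds are likewise
obtained by testing many objects against a few reference ones.

The paper is organized as follows.
Section~\ref{def-sec} contains the definitions and the standard facts that we use.
In Section~\ref{equi-sec} we state the results and prove the upper bounds.
In Section~\ref{fusion-sec} we convert links into knots and show that the linking numbers can be recovered (Theorem~\ref{key-theo}).
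Section~\ref{prime-sec} gives a condition for the obtained knots to be prime.
Rulers are constructed in Section~\ref{ruler-sec}, and the proofs of the results are completed in Section~\ref{app-sec}.
In the Appendix we show that the ratio of the two stick numbers is at most four.

\section{Polygons and rectangular diagrams}\label{def-sec}

\begin{conv}
Knot types are ambient isotopy classes of unoriented knots in~$\mathbb S^3=\mathbb R^3\cup\{\infty\}$.
Links are oriented, and their components are numbered. Logarithms are natural, and all constants, including those implied by~$O(\cdot)$, are absolute.
\end{conv}

\begin{defi}
\emph{The stick number}~$s(K)$ of a knot~$K$ is the least number of edges of an embedded closed polygon in~$\mathbb R^3$ isotopic to~$K$.
\emph{The equilateral stick number}~$e(K)$ is defined in the same way using only polygons all of whose edges have unit length.
\end{defi}

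\begin{defi}
\emph{A rectangular diagram} is a planar link diagram made of horizontal and vertical edges, no two of which are collinear,
in which the vertical edge is overpassing at every crossing. \emph{The arc index}~$\alpha(K)$ is the least number of vertical edges
in a rectangular diagram of~$K$ (see~\cite{Cr,Dy}).
\end{defi}

We denote by~$S(n)$, $E(n)$, and~$A(n)$ the numbers of knot types with~$s\leqslant n$, $e\leqslant n$, and~$\alpha\leqslant n$, respectively.
The corresponding numbers of prime knot types are denoted by~$S'(n)$, $E'(n)$, and~$A'(n)$.
A knot with~$s\leqslant n$ or~$\alpha\leqslant n$ has a diagram with fewer than~$n^2$ crossings.

The following facts are standard.

\smallskip\noindent(F1) The Conway polynomial satisfies~$\nabla(L_+)-\nabla(L_-)=z\nabla(L_0)$.
For a knot, it lies in~$1+z^2\mathbb Z[z^2]$, does not depend on the orientation, and is multiplicative under connected sum.
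For a two-component link with linking number~$a$ it equals~$az+O(z^3)$. For a three-component link with pairwise
linking numbers~$a,b,c$ it equals~$(ab+bc+ca)z^2+O(z^4)$, see~\cite{Ho}.

\smallskip\noindent(F2) The JSJ-decomposition of a knot exterior is unique up to isotopy. Any collection of disjoint submanifolds,
each of which has hyperbolic interior and is bounded by an incompressible torus that is not boundary-parallel, is isotopic to a collection of JSJ-pieces
(see~\cite{JS,Bu}).

\smallskip\noindent(F3) There is a constant~$C_0$ such that the exterior of a knot having a diagram with at most~$c$ crossings, $c\geqslant1$, has at most~$C_0c$
JSJ-pieces. Indeed, the exterior has a triangulation with~$O(c)$ tetrahedra~\cite{HLP}, and the Kneser--Haken bound for the number of disjoint non-parallel
closed incompressible surfaces is linear in the number of tetrahedra (see the proof of~\cite[Proposition~1.7]{Ha}).

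\smallskip\noindent(F4) Let~$K$ be the connected sum of~$r\geqslant2$ prime knots. Then its exterior is the union of a Seifert fibered JSJ-piece
and the exteriors~$Y_1,\ldots,Y_r$ of the summands. The~$Y_k$ lie in disjoint balls each meeting~$K$ in one arc, and~$K$ has
winding number one in each solid torus~$\overline{\mathbb S^3\setminus Y_k}$. In the exterior of a prime knot, any properly embedded annulus
bounded by two meridians is boundary-parallel. A knot having non-zero winding number in a knotted solid torus is non-trivial (see~\cite{Bu,Ro}).

\section{Equilateral polygons}\label{equi-sec}

Clearly, $s(K)\leqslant e(K)$ for every knot. The following statement shows that equality is exceptional.

\begin{theo}\label{main-theo}
For all sufficiently large~$n$, the inequality
$$e(K)>\Bigl(\frac32-\frac{4\log\log n}{\log n}\Bigr)n$$
holds for all knot types~$K$ with~$s(K)\leqslant n$ except for a proportion of at most~$(\log n)^{-n}$.
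The same is true among prime knot types. In particular, there are infinitely many prime knots with~$e(K)>s(K)$.
\end{theo}

It is deduced from the following count.

\begin{theo}\label{count-theo}
We have
\begin{align*}
3n\log n-6n\log\log n-O(n)&\leqslant\log S'(n)\leqslant\log S(n)\leqslant3n\log n+O(n),\\
2n\log n-4n\log\log n-O(n)&\leqslant\log A'(n)\leqslant\log A(n)\leqslant2n\log n,
\end{align*}
and~$\log E(n)\leqslant2n\log n+O(n)$.
\end{theo}

The lower bounds and Theorem~\ref{main-theo} are proved in Section~\ref{app-sec}. Here we establish the upper bounds,
by a standard application of the following result.

\begin{theo}[\cite{BPR}]\label{bpr-theo}
Let~$Z\subset\mathbb R^k$ be a real algebraic set of dimension~$k'$ defined by polynomials of degree at most~$d$,
and let~$f_1,\ldots,f_u$ be polynomials of degree at most~$d$. Then the set~$\{x\in Z:f_1(x)\cdots f_u(x)\ne0\}$
has at most
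$$d(2d-1)^{k-1}\sum_{j=0}^{k'}\binom uj4^j$$
connected components.
\end{theo}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{count-theo}]
A rectangular diagram with~$\nu$ vertical edges is determined combinatorially by two permutations of~$\nu$ elements.
Hence~$A(n)\leqslant n(n!)^2\leqslant n^{2n}$.

Polygons with fewer than six edges are unknotted, so let~$\nu\geqslant6$. With vectors~$v_1,\ldots,v_{\nu-1}\in\mathbb R^3$ we associate the closed
polygon having vertices~$P_0=0$ and~$P_i=v_1+\ldots+v_i$. Let~$Z$ be either~$(\mathbb R^3)^{\nu-1}$ or~$(\mathbb S^2)^{\nu-1}$.
Up to translation, every $\nu$-gon arises from a point of the first set, and every equilateral $\nu$-gon from a point of the second.
(We do not require the last edge to have unit length.)

For each pair of non-adjacent edges, let~$P_a,P_b,P_c,P_d$, $a<b<c<d$, be their endpoints, and consider the cubic polynomial
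$$\det(P_b-P_a,\,P_c-P_b,\,P_d-P_c).$$
There are fewer than~$\nu^2$ of these. None of them vanishes identically on~$Z$: the three columns are sums of disjoint groups of
the~$v_i$, and we can make the~$v_i$ in these groups equal to the three basis vectors, respectively. Since~$Z$ is a connected analytic manifold,
the set~$Z^\circ$ on which none of the polynomials vanishes is dense in~$Z$.
A small perturbation of an embedded polygon preserves its knot type. So every knot type represented by a point of~$Z$ is represented by a point of~$Z^\circ$.

For a point of~$Z^\circ$, any two non-adjacent edges are skew. This also implies that no three successive vertices are collinear.
Thus the polygon is embedded, and its knot type is constant on each connected component of~$Z^\circ$.
Put~$k'=\dim Z$ and note that~$\nu\leqslant k'\leqslant\nu^2$. By Theorem~\ref{bpr-theo} the number of components is at most
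$$3\cdot5^{3\nu}\cdot4^{k'}\sum_{j=0}^{k'}\binom{\nu^2}j\leqslant3\cdot5^{3\nu}\cdot(12\nu)^{k'}.$$
We have~$k'<3\nu$ in the first case and~$k'<2\nu$ in the second. It remains to sum over~$\nu\leqslant n$.
\end{proof}

\section{Fusions of a link}\label{fusion-sec}

\begin{defi}
For a link~$L=L_1\cup\ldots\cup L_m$ put~$\ell_{ij}=\lk(L_i,L_j)$. The table~$(|\ell_{ij}|)_{1\leqslant i<j\leqslant m}$ is called \emph{the code of~$L$}.
\end{defi}

\begin{defi}\label{fusion-def}
Let~$L_0$ be an oriented unknot disjoint from~$L$ and such that
$$d_i:=\lk(L_i,L_0)+\sum_{1\leqslant j\leqslant m,\ j\ne i}\ell_{ij}\ne0\qquad\text{for all }i=1,\ldots,m.$$
Let~$\beta_1,\ldots,\beta_m$ be disjoint bands, where~$\beta_i$ joins~$L_0$ to~$L_i$ compatibly with the orientations and is otherwise disjoint from~$L_0\cup L$.
Suppose there are disjoint balls~$W_1,\ldots,W_m$ such that~$W_i$ misses~$L_0\cup L$ and the bands other than~$\beta_i$, and meets~$\beta_i$
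in a subband whose core is tied in~$W_i$ into a figure eight knot.
The knot~$K$ obtained from~$L_0\cup L$ by surgery along all the bands is called \emph{a fusion of~$L$}.
\end{defi}

\begin{lemm}\label{cost-lem}
There is a constant~$C_1$ with the following properties.
\begin{enumerate}
\item
Every polygonal link with~$N$ edges and~$m$ components has a fusion~$K$ with~$s(K)\leqslant N+C_1m$.
\item
Every $m$-component link having a rectangular diagram with~$N$ vertical edges has a fusion~$K$ with~$\alpha(K)\leqslant N+C_1m$.
\end{enumerate}
\end{lemm}

\begin{proof}
Consider the box~$Q=[-1;1]^2\times[-1;2]$ and the oriented segments~$a=[-1;1]\times\{(0,0)\}$ and~$b=\{0\}\times[-1;1]\times\{1\}$ in it.
We fix once and for all two polygonal tangles in~$Q$ having the same endpoints as~$a\cup b$. The first is obtained by joining~$a$ to~$b$ with a band
tied into a figure eight knot. The second is obtained in the same way after replacing~$a$ by an unknotted arc that clasps~$b$ once.

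(1) Take for~$L_0$ a generic triangle far from~$L$, and choose one of its edges. For each~$i$ draw a line through an interior point of this edge and an interior point
of an edge of~$L_i$. The two edges are skew. So, for a generic choice of the points, these~$m$ lines are pairwise disjoint and meet~$L_0\cup L$ only at the chosen points.
Therefore, there are affine embeddings of~$Q$ with disjoint thin images such that the $i$th image meets~$L_0\cup L$ exactly in the images of~$a$ and~$b$,
which lie on~$L_0$ and~$L_i$, respectively, with the correct orientations.

Replace~$a\cup b$ in the $i$th copy of~$Q$ by the first tangle if~$\sum_{j\ne i}\ell_{ij}\ne0$, and by the second one otherwise. The clasps leave~$L_0$ unknotted
and ensure that~$d_i\ne0$. Since the figure eight knot is amphichiral, it does not matter whether the embeddings preserve orientation.
The result is a fusion of~$L$, and each replacement adds a bounded number of edges.

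(2) Take for~$L_0$ a tall rectangle to the right of the diagram. From a vertical edge of each~$L_i$, at a generic height, push a thin horizontal finger to the right until it nearly touches~$L_0$.
The finger passes under the vertical edges and misses the horizontal ones. So this is an isotopy, and it adds two vertical edges.
In a small square containing the tip of the finger and a piece of~$L_0$, insert a fixed rectangular diagram of the appropriate tangle.
Finitely many such diagrams cover all choices of orientations. Finally, perturb the edges so that no two are collinear.
\end{proof}

Let~$K$ be a fusion of~$L$. Remove from~$W_i$ an open tube around the subband~$W_i\cap\beta_i$. What remains is a copy~$X_i$ of the exterior of the figure eight knot,
and it is disjoint from~$K$. The closure~$V_i$ of~$\mathbb S^3\setminus X_i$ is a solid torus. A cross-section~$D_i$ of the tube is a meridian disc of~$V_i$.
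It meets~$\beta_i$ in a transverse arc, and hence meets~$K$ in two points of opposite signs.

Let~$\mu_i,\lambda_i\in H_1(\partial X_i)$ be the primitive classes vanishing in~$V_i$ and~$X_i$, respectively, with signs chosen so that~$\mu_i\cdot\lambda_i=1$ on~$\partial X_i$.
For~$t\in\mathbb Z^m$, replace each~$X_i$ by a solid torus whose meridian is~$\lambda_i+t_i\mu_i$. This meridian meets~$\mu_i$ once.
So~$W_i$ becomes a ball in which the tube is unknotted, and the whole manifold is again~$\mathbb S^3$.
We denote the image of~$K$ in it by~$K(t)$. This knot is obtained from~$L_0\cup L$ by surgery along the same bands with their figure eight knots untied,
and increasing~$t_i$ by one adds a full twist to the $i$th band.

Put~$F(t)=\nabla(K(t))$. We denote by~$\delta_iF$ the increment of~$F$ when~$t_i$ increases by one, and by~$[z^k]f$ the coefficient of~$z^k$ in a polynomial~$f$.

\begin{lemm}\label{formula-lem}
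For~$i\ne j$ and any~$t$ we have
\begin{equation}\label{lk-eq}
\ell_{ij}^2=\bigl|[z^2]\delta_iF\cdot[z^2]\delta_jF-[z^4]\delta_i\delta_jF\bigr|.
\end{equation}
\end{lemm}

\begin{proof}
The two edges of a band are oppositely oriented. So adding a full twist amounts to a crossing change whose oriented smoothing cuts the band.
Denote by~$K_i$ and~$K_{ij}$ the links obtained from~$K(t)$ by cutting the $i$th band and both the $i$th and the $j$th bands, respectively.
By the skein relation,
$$\delta_iF=\varepsilon_iz\,\nabla(K_i),\qquad\delta_i\delta_jF=\varepsilon_i\varepsilon_jz^2\,\nabla(K_{ij}),$$
where the sign~$\varepsilon_i$ depends only on the handedness of the twist in the $i$th band.

The link~$K_i$ consists of~$L_i$ and a band sum of the other components, and its linking number is~$d_i$.
The link~$K_{ij}$ consists of~$L_i$, $L_j$, and a band sum of the others. Its linking numbers are~$\ell_{ij}$, $d_i-\ell_{ij}$, and~$d_j-\ell_{ij}$,
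and the sum of their pairwise products is~$d_id_j-\ell_{ij}^2$. By~(F1),
\begin{equation}\label{coef-eq}
[z^2]\delta_iF=\varepsilon_id_i,\qquad[z^4]\delta_i\delta_jF=\varepsilon_i\varepsilon_j(d_id_j-\ell_{ij}^2),
\end{equation}
which implies~\eqref{lk-eq}.
\end{proof}

\begin{lemm}\label{jsj-lem}
The tori~$\partial X_i$ are incompressible in the exterior of~$K$, and~$X_1,\ldots,X_m$ are pieces of its JSJ-decomposition.
\end{lemm}

\begin{proof}
The torus~$\partial X_i$ is incompressible in~$X_i$. Suppose it is compressible in~$V_i\setminus K$. Then~$K$ lies in a ball in~$V_i$.
Hence the knot obtained by replacing~$X_i$ alone with a solid torus, as above, does not depend on~$t_i$.
But the computation giving the first equality in~\eqref{coef-eq} applies equally when the other bands remain knotted. It shows
that the Conway polynomial of this knot does depend on~$t_i$, since~$d_i\ne0$. This is a contradiction.

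The torus~$\partial X_i$ is not boundary-parallel, as~$K$ has winding number zero in~$V_i$. The interior of~$X_i$ is hyperbolic, so~(F2) applies.
\end{proof}

We can now prove the statement on which the count rests.

\begin{theo}\label{key-theo}
Let~$\mathcal L$ be a finite family of $m$-component links with pairwise distinct codes. Suppose that for each of them a fusion is chosen that has
a diagram with at most~$n^2$ crossings. Then the chosen fusions represent at least~$|\mathcal L|\,(C_0n^2)^{-m}$ knot types.
\end{theo}

\begin{proof}
Fix a knot~$K^*$ and the JSJ-decomposition of its exterior. Suppose that the fusion~$K$ chosen for~$L\in\mathcal L$ is isotopic to~$K^*$.
By Lemma~\ref{jsj-lem} and~(F2) there is an orientation-preserving self-homeomorphism of~$\mathbb S^3$ taking~$K$ to~$K^*$ and~$(X_1,\ldots,X_m)$ to
an ordered $m$-tuple of JSJ-pieces.

The pair~$(\mu_i,\lambda_i)$ is determined, up to a common sign, by the submanifold~$X_i$ of the oriented sphere. Therefore, the $m$-tuple determines the knot types~$K(t)$,
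and hence the function~$F$. By Lemma~\ref{formula-lem} it determines the code of~$L$, and hence~$L$ itself.
By~(F3) there are at most~$(C_0n^2)^m$ such $m$-tuples.
\end{proof}

\section{Primeness of fusions}\label{prime-sec}

This section is needed only for the assertions about prime knots.

\begin{defi}
A link~$L_1\cup\ldots\cup L_m$ is called \emph{admissible} if all its components are unknotted and
the graph on~$\{1,\ldots,m\}$ whose edges are the pairs with~$\ell_{ij}\ne0$ is connected.
\end{defi}

\begin{prop}\label{prime-prop}
Any fusion of an admissible link is a prime knot.
\end{prop}

\begin{proof}
A fusion~$K$ is non-trivial by Lemma~\ref{jsj-lem}. Suppose it is composite, and let~$Y_1,\ldots,Y_r$ be as in~(F4).
Since the~$X_i$ are hyperbolic JSJ-pieces, we may assume that each of them lies in the interior of some~$Y_k$.

\smallskip\noindent\emph{Case 1: the~$X_i$ do not all lie in the same~$Y_k$.}
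By admissibility there are~$i,j$ with~$\ell_{ij}\ne0$ such that~$X_i$ and~$X_j$ lie in different~$Y_k$'s.
The knot~$K(t)$ is then a connected sum in which~$t_i$ affects only one summand and~$t_j$ only another one.
With the other parameters fixed, we get~$F=f(t_i)g(t_j)$, where~$f$ and~$g$ take values in~$1+z^2\mathbb Z[z^2]$. Hence
$$[z^4]\delta_i\delta_jF=[z^2]\delta_if\cdot[z^2]\delta_jg=[z^2]\delta_iF\cdot[z^2]\delta_jF.$$
Now~\eqref{lk-eq} gives~$\ell_{ij}=0$, a contradiction.

\smallskip\noindent\emph{Case 2: all the~$X_i$ lie in~$Y_1$.}
Put~$Y=Y_2$ and~$D=D_1\cup\ldots\cup D_m$. Isotope~$Y$ in the complement of~$K\cup X_1\cup\ldots\cup X_m$ so that~$\partial Y$ meets~$D$ transversely
in the least possible number of circles. We claim that there are none.

The torus~$\partial Y$ is incompressible and the exterior of~$K$ is irreducible. So, by the innermost disc argument, every circle encloses in its disc~$D_i$
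one or both points of~$D_i\cap K$. Such a circle is homotopic in~$\mathbb S^3\setminus K$ to a meridian of~$K$ or to~$\mu_i$.
Neither is null-homotopic, so all the circles are essential, and hence parallel, in~$\partial Y$.

A circle that is innermost in~$D$ bounds a disc which meets~$K$ and therefore lies in the solid torus~$V=\overline{\mathbb S^3\setminus Y}$.
Thus all the circles are meridians of~$V$. They have linking number~$\pm1$ with~$K$, so each of them encloses exactly one point of~$D\cap K$.
Since~$\partial D$ and~$K$ lie outside~$Y$, all components of~$D\cap Y$ are annuli bounded by meridians.
By~(F4) they are boundary-parallel in~$Y$, and an outermost one can be removed by an isotopy. This proves the claim.

Thus~$K\cup D\subset V$. Cutting all the bands along~$D$ we obtain a link in~$V$ that is isotopic in~$\mathbb S^3$ to~$L_0\cup L$ and is homologous in~$V$ to~$K$.
Some component of it has non-zero winding number in~$V$, and is therefore knotted by~(F4). This contradicts admissibility.
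\end{proof}

\section{Rulers}\label{ruler-sec}

Throughout this section~$p\geqslant2$, $q\geqslant1$, and~$M\geqslant400$ are integers. We construct links in which~$q$ components, with about~$p$ vertices each,
can be varied. The other components are fixed, and they measure the coordinates of the vertices with precision of order~$1/M$.

\begin{lemm}\label{stick-lem}
Put~$m=q+4(p+1)(4M+1)+1$. There are at least~$(M/400)^{3pq}$ admissible polygonal $m$-component links with pairwise distinct codes,
each having at most~$pq+4m$ edges.
\end{lemm}

\begin{proof}
For~$k=0,\ldots,p+1$ let~$O_k=((-1)^k,0,k)$, and let~$Q_k$ be the open cube~$O_k+(-\frac1{10};\frac1{10})^3$.
By \emph{a zigzag} we mean a polygonal path~$P_0P_1\ldots P_{p+1}$ with~$P_k\in Q_k$.
It is the graph of a function~$z\mapsto(x(z),y(z))$ with~$|x|,|y|<2$. On every edge we have~$\frac32\leqslant|dx/dz|\leqslant3$ and~$|dy/dz|\leqslant1$,
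and the sign of~$dx/dz$ alternates from edge to edge. The links are constructed in three steps.

\smallskip\noindent\emph{Step 1: the rulers.}
For~$j=-2M,\ldots,2M$ put~$r_j=6+j/M$. For each~$k=0,\ldots,p$, draw in each of the planes~$z=k+\frac15$ and~$z=k+\frac25$ the boundaries of the rectangles
$$[-r_j;j/M]\times[-r_j;r_j],\qquad j=-2M,\ldots,2M.$$
In each of the planes~$z=k+\frac35$ and~$z=k+\frac45$ do the same with~$x$ and~$y$ exchanged. The rectangles in one plane are strictly nested, so we get~$4(p+1)(4M+1)$
disjoint unknots. These are the rulers. We add one more fixed component, the quadrilateral with vertices
$$(-3,-3,0),\quad(-3,-3,p+1),\quad(-10,-3,p+1),\quad(-10,-3,0).$$
It has linking number~$\pm1$ with every ruler.

\smallskip\noindent\emph{Step 2: the variable components.}
Call a zigzag \emph{standard} if~$P_0=O_0$, $P_{p+1}=O_{p+1}$, and~$P_k\in O_k+\frac{40}M\mathbb Z^3$ for all~$k$. Each coordinate of each of~$P_1,\ldots,P_p$
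has at least~$M/200-1\geqslant M/400$ possible values. Choose an arbitrary sequence of~$q$ standard zigzags, and close each of them by the three edges
$$O_{p+1}\to(10,0,p+1)\to(10,0,0)\to O_0.$$
Each closed zigzag has~$p+4$ edges. It is unknotted, being the union of two arcs that are monotone in~$z$.

Now perturb the vertices of the closed zigzags, by a sufficiently small amount less than~$1/M$, so that all~$m$ components become disjoint.
The obtained link has~$q(p+4)+4(m-q)=pq+4m$ edges. Every closed zigzag links the rulers with~$j=2M$, so the link is admissible.

\smallskip\noindent\emph{Step 3: reading the code.}
Consider the $j$th ruler in a plane~$z=\zeta$ of the first kind. The closing edges miss the rectangle that it bounds.
So the absolute value of its linking number with a closed zigzag is~$1$ if~$x(\zeta)<j/M$, and~$0$ otherwise. The same holds for~$y$ in the planes of the second kind.

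Suppose that two perturbed zigzags, with vertices~$P_k=(x_k,y_k,z_k)$ and~$\tilde P_k=(\tilde x_k,\tilde y_k,\tilde z_k)$, have the same absolute linking numbers with all rulers.
Let~$f_k$ and~$\tilde f_k$ be the affine functions expressing~$x$ through~$z$ on the edges~$P_kP_{k+1}$ and~$\tilde P_k\tilde P_{k+1}$.
Their difference has absolute value at most~$1/M$ at~$z=k+\frac15$ and at~$z=k+\frac25$. So its slope is at most~$10/M$ in absolute value, and
$$|f_k-\tilde f_k|\leqslant8/M\quad\text{on }\bigl[k-\tfrac1{10};k+\tfrac{11}{10}\bigr].$$
The same estimate holds for the affine functions expressing~$y$.

Let~$1\leqslant k\leqslant p$. The function~$f_k-f_{k-1}$ vanishes at~$z_k$, and its slope is at least~$3$ in absolute value. Its absolute value at~$\tilde z_k$ is at most~$16/M$,
since~$\tilde f_k-\tilde f_{k-1}$ vanishes there. Hence~$|z_k-\tilde z_k|\leqslant6/M$. It follows that~$|x_k-\tilde x_k|$ and~$|y_k-\tilde y_k|$ are at most~$8/M+3\cdot6/M=26/M$.
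Before the perturbation, the corresponding coordinates thus differed by less than~$28/M$. Since they differed by multiples of~$40/M$, they were equal.

So the code of the link determines the sequence of standard zigzags, and there are at least~$(M/400)^{3pq}$ such sequences.
\end{proof}

\begin{lemm}\label{rect-lem}
Put~$m=q+2pM+1$. There are~$M^{2pq}$ admissible $m$-component links with pairwise distinct codes, each having a rectangular diagram
with at most~$pq+4m$ vertical edges.
\end{lemm}

\begin{proof}
For~$k=1,\ldots,p$ choose~$x_k$ and~$y_k$ among the~$M$ numbers~$k+\frac{2j-1}{4M}$, $j=1,\ldots,M$. By \emph{a staircase} we mean the simple closed polygon with successive vertices
$$(x_1,y_1),\ (x_2,y_1),\ (x_2,y_2),\ (x_3,y_2),\ \ldots,\ (x_p,y_p),\ (x_1,y_p).$$
It has~$p$ vertical edges. The rulers are the boundaries of the rectangles
$$\bigl[k-\tfrac14;k+\tfrac j{2M}\bigr]\times\bigl[k-\tfrac14;k+\tfrac34\bigr],\qquad k=1,\ldots,p,\quad j=1,\ldots,M,$$
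and of their images under the exchange of~$x$ and~$y$.

Take~$q$ arbitrary staircases, the staircase with~$x_k=y_k=k+\frac1{4M}$ for all~$k$, and all~$2pM$ rulers. Shift the edges slightly so that no two are collinear.
We get a rectangular diagram with~$pq+p+4pM\leqslant pq+4m$ vertical edges, all of whose components are unknotted.

The linking number of a ruler with a staircase is the algebraic number of crossings of the vertical sides of the ruler with the horizontal edges of the staircase.
A horizontal edge contributes~$\pm1$ if exactly one of its ends is inside the ruler, and~$0$ otherwise. The only vertex of a staircase that can lie inside
a ruler with the index~$k$ is~$(x_k,y_k)$. So the absolute linking numbers tell, for all~$j$ and~$k$, whether~$x_k<k+\frac j{2M}$ and whether~$y_k<k+\frac j{2M}$.
Hence the code determines all the staircases.

The fixed staircase links every ruler, and every staircase links the rulers with~$j=M$. So the links are admissible.
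\end{proof}

\section{Applications}\label{app-sec}

\begin{proof}[Proof of the lower bounds in Theorem~\ref{count-theo}]
Let~$n$ be large. Put
$$p=\lfloor\log n\rfloor,\qquad M=\Bigl\lfloor\frac n{(\log n)^2}\Bigr\rfloor,$$
and let~$q$ be the largest integer with~$pq\leqslant n-20(4+C_1)n/\log n$. Then~$pq=n-O(n/\log n)$.
In both Lemmas~\ref{stick-lem} and~\ref{rect-lem} we have~$m\leqslant20n/\log n$, and hence
$$pq+4m+C_1m\leqslant n.$$

By Lemma~\ref{cost-lem}, every link provided by Lemma~\ref{stick-lem} has a fusion with stick number at most~$n$. This fusion is prime by Proposition~\ref{prime-prop}.
Theorem~\ref{key-theo} gives
$$\log S'(n)\geqslant3pq\log(M/400)-m\log(C_0n^2).$$
The last term is~$O(n)$, and~$\log(M/400)=\log n-2\log\log n-O(1)$. Therefore,
$$\log S'(n)\geqslant3n\log n-6n\log\log n-O(n).$$
Using Lemma~\ref{rect-lem} in place of Lemma~\ref{stick-lem} we get in the same way
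$$\log A'(n)\geqslant2pq\log M-m\log(C_0n^2)\geqslant2n\log n-4n\log\log n-O(n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main-theo}]
Let~$n'$ be the integer part of~$(3/2-4\log\log n/\log n)n$. A knot violating the asserted inequality has~$e(K)\leqslant n'$. By Theorem~\ref{count-theo},
$$\log E(n')\leqslant2n'\log n'+O(n)\leqslant3n\log n-8n\log\log n+O(n).$$
Comparing this with the lower bound for~$S'(n)$ we obtain
$$\frac{E(n')}{S(n)}\leqslant\frac{E(n')}{S'(n)}\leqslant\exp\bigl(-2n\log\log n+O(n)\bigr),$$
which is less than~$(\log n)^{-n}$ for large~$n$.
\end{proof}

\begin{rema}
The upper bound for~$E(n)$ does not use that the prescribed lengths are equal. For any list of~$n$ positive numbers, the polygons having these edge lengths represent
at most~$\exp(2n\log n+O(n))$ knot types. So, for large~$n$, every such list misses almost all knots that can be built from~$n$ sticks.
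\end{rema}

\begin{rema}
The proof does not exhibit a particular knot with~$e(K)>s(K)$, and it says nothing about knots in the tables.
All fusions are satellite knots, so the case of hyperbolic knots is not settled here.
Theorem~\ref{main-theo} and Proposition~\ref{four-prop} below give
$$\frac32\leqslant\limsup_{s(K)\to\infty}\frac{e(K)}{s(K)}\leqslant4,$$
and we do not know the exact value.
\end{rema}

\section{Appendix: four equal sticks can replace one}\label{append-sec}

\begin{prop}\label{four-prop}
For every knot~$K$ we have~$e(K)\leqslant4s(K)$.
\end{prop}

\begin{proof}
We may assume that~$K$ is non-trivial. Represent it by a polygon~$P_1\ldots P_n$ with~$n=s(K)$, no four vertices of which are coplanar. Indices are taken modulo~$n$.
Let~$v_i$ be the unit vector in the direction from~$P_i$ to~$P_{i+1}$. These vectors are pairwise distinct.

Choose unit vectors~$w_i\perp v_i$ so that the segments~$I_i=v_i+[0;1]w_i$ are pairwise disjoint, and
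the plane~$\Pi_i$ through the $i$th edge parallel to~$w_i$ does not contain the next edge.
This can be done for one~$i$ after another, since only finitely many choices of~$w_i$ are excluded at each step.

Scale the polygon about the origin by a small factor~$\eta>0$. For a small~$\varepsilon>0$ put~$u_i=v_i\cos\varepsilon+w_i\sin\varepsilon$. In the plane~$\Pi_i$ consider
the parallelogram~$G_i=[P_i;P_{i+1}]+[0;1]u_i$. Attach to its side~$[P_i+u_i;P_{i+1}+u_i]$, from the outside, the isosceles triangle~$T_i$ with legs of unit length.
The union~$G_i\cup T_i$ is a pentagonal disc. One of its sides is the $i$th edge of the polygon, and the other four have unit length.

As~$\eta,\varepsilon\to0$, the triangle~$T_i$ tends to~$I_i$ and the parallelogram~$G_j$ tends to~$[0;1]v_j$. The segment~$I_i$ meets the closed unit ball only at~$v_i$.
So, for all sufficiently small~$\eta$ and~$\varepsilon$, the triangle~$T_i$ is disjoint from~$G_j\cup T_j$ whenever~$j\ne i$.

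Fix such an~$\eta$ and let~$\varepsilon\to0$. Then~$G_i$ tends to a segment of the line containing the $i$th edge. For non-adjacent edges these lines are skew,
so the corresponding parallelograms become disjoint. The parallelogram~$G_{i+1}$ lies in the sector with vertex~$P_{i+1}$ spanned by~$v_{i+1}$ and~$u_{i+1}$.
For small~$\varepsilon$ this sector meets~$\Pi_i$ only at~$P_{i+1}$.

Thus the pentagons meet one another only at the common vertices of adjacent edges. Pushing each edge across its pentagon is an isotopy,
and it produces an equilateral polygon with~$4n$ edges.
\end{proof}

\end{document}
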